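\documentclass[11pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ep}{\epsilon}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\bb}{\mathbb{B}}
\newcommand{\mg}{\mathcal{G}}
\newcommand{\ms}{\mathfrak{m}}
\newcommand{\ra}{\rightarrow}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Soliton resolution for typical data]{Soliton resolution for typical solutions of the discrete nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the soliton resolution conjecture for statistically typical large data of the focusing cubic discrete nonlinear Schr\"odinger equation on $\zz^d$, $d\ge 3$, at every energy and every temperature. As $t\ra\infty$, the solution approaches in $\ell^2$ a free wave plus at most one soliton, whose mass we compute. We also show that the conjecture fails on an open set of data.
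\end{abstract}

\maketitle

\section{Introduction}
The focusing cubic discrete nonlinear Schr\"odinger equation (discrete NLS) for a complex-valued function $u(t,x)$ of $t\in\rr$ and $x\in\zz^d$ is
\begin{equation}\label{dnls}
i\partial_t u=-\Delta u-|u|^2u,
\end{equation}
where $\Delta$ is the nearest-neighbor Laplacian. The $\ell^2$ norm is conserved, so all $\ell^2$ data have global solutions. A \emph{soliton} is a solution $e^{i\omega t}Q$ with $0\ne Q\in\ell^2$. The soliton resolution conjecture predicts that a generic solution of such an equation eventually separates into solitons and a solution of the linear equation \cite{Tao09}. The meaning of `generic' is part of the problem.

Resolution has been proved for several integrable equations (e.g.,\ \cite{BJM,GGM}) and for some equations with special structure, such as the radial energy-critical wave equation \cite{DKM}. For non-integrable Schr\"odinger equations with a power nonlinearity, the known large-data decompositions are weaker and do not identify the localized part as a sum of solitons; see \cite{Tao07,HJW}.

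A statistical approach goes back to Lebowitz, Rose and Speer \cite{LRS}. Chatterjee and Kirkpatrick \cite{CK} found that in $d\ge3$ the Gibbs measure of the discrete NLS has a first-order phase transition, beyond which one site holds most of the mass. They asked whether such results can determine the long-term behavior of solutions. Chatterjee \cite{Ch} then proposed that `generic' should mean typical among the functions of given mass and energy on a large box. For mass-subcritical powers, he showed that typical solutions on a large torus spend most of their time near a soliton in the supremum norm. The equilibrium theory has since been developed in \cite{DKK,KR,TW,FOOT}. These works describe a random function at one time, or its evolution on a compact domain. They do not give the convergence as $t\ra\infty$ that the conjecture asserts, for which the radiation must be able to escape.

In this article we draw the initial data from these ensembles and solve \eqref{dnls} on all of $\zz^d$. We obtain the following for every $d\ge3$.
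\begin{itemize}
\item For every sufficiently large mass and every energy, a typical solution approaches in $\ell^2$ a free wave plus at most one soliton. The mass may grow almost as fast as the surface area of the box. There is no symmetry or spectral assumption.
\item The mass of the soliton is given by an explicit formula.
\item Resolution also holds under the Gibbs measure at every temperature. The transition of \cite{CK} is exactly the transition from scattering to convergence to a soliton.
\item Resolution fails on an open subset of $\ell^2$. Thus the conjecture for \eqref{dnls} is false if `generic' means open and dense, or residual.
\end{itemize}

The results are stated in Section \ref{results}. They do not follow from the usual asymptotic stability of solitons, because the radiation is not small: its mass is unbounded and can far exceed that of the soliton. Nor is it Gaussian. We control it through concentration of measure for odd Lipschitz functions, applied to the solution map of a truncated equation.

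Several ingredients are borrowed. Our concentration inequality adapts to a nonconvex set the Brunn--Minkowski argument of Arias-de-Reyna, Ball and Villa \cite{ABV}. The modulation method is that of \cite{SW,BP}. The closest dynamical results are those of Bambusi \cite{Bam} and Maeda and Yoneda \cite{MY}, on small perturbations of one-site breathers in one dimension with high-power nonlinearities. The idea that a tall breather acts on its surroundings as a Dirichlet condition comes from there. Two-frequency breathers are due to MacKay and Aubry \cite{MA} and Johansson and Aubry \cite{JA}, and Maeda \cite{Ma} proved the asymptotic stability of small ones in a potential on $\zz$. For small random perturbations of continuum solitons, see \cite{Camps,KM}.

\section{Set-up and statements of main results}\label{results}
Fix $d\ge3$. Let $V=\{0,\dots,L-1\}^d$ and $n=L^d$. Let $A_V$ be the adjacency matrix of $V$, regarded either as a subgraph of $\zz^d$ or as a discrete torus. Everything below holds for both choices. The mass, kinetic energy and energy of $f\in\cc^V$ are
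\[
M(f)=\sum_x|f_x|^2,\qquad H_0(f)=2dM(f)-\jb{f,A_Vf},
\]
\[
H(f)=H_0(f)-\frac12\sum_x|f_x|^4 .
\]
Note that $0\le H_0\le4dM$. We extend $f$ by zero to $\zz^d$. With the first choice of $A_V$, $M$ and $H$ are the conserved quantities of \eqref{dnls}. With the second, the measures below are invariant under the discrete NLS on the torus.

Let $u$ solve \eqref{dnls} on $\zz^d$ with $u(0)=f$, and write $\|\cdot\|$ for the $\ell^2$ norm. Say that $f$ \emph{resolves} if there are $u_+,Q\in\ell^2(\zz^d)$, $\omega\in\rr$ and a real $C^1$ function $\gamma$ such that $\Delta Q+|Q|^2Q=\omega Q$, $\gamma'(t)\ra\omega$, and
\begin{equation}\label{resolve}
\lim_{t\ra\infty}\bigl\|u(t)-e^{i\gamma(t)}Q-e^{it\Delta}u_+\bigr\|=0.
\end{equation}
The \emph{soliton mass} $\ms(f):=\|Q\|^2$ is determined by $f$. When it is zero, we say that $f$ \emph{scatters}.

Our first ensemble is the uniform distribution on
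\[
K=K(m,E):=\{f\in\cc^V: M(f)\le m,\ H(f)\le E\}.
\]
The main theorem says that nearly all of $K$ resolves, whatever the value of~$E$.

\begin{thm}\label{main}
Take any $\alpha,\ep\in(0,1)$. There is a constant $C$ depending only on $d$, $\alpha$ and $\ep$ such that the following holds. Suppose that $L\ge C$ and $C\le m\le L^{d-1-\alpha}$. Let $E$ be any number such that $K(m,E)$ has positive volume, and let $\psi$ be uniformly distributed on $K(m,E)$. Then with probability $\ge1-\exp(-L^{\alpha/4})$, $\psi$ resolves and
\begin{equation}\label{formula}
\Bigl|\ms(\psi)-\sqrt{(4dm-2E)_+}\Bigr|\le\ep\sqrt m .
\end{equation}
\end{thm}

Formula \eqref{formula} has a simple reading. The kinetic energy is close to $2dm$, its value for white noise, and a soliton with potential energy about $-\ms^2/2$ brings the total down to $E$. For example, at $E=0$ the soliton has mass about $2\sqrt{dm}$, and almost all of the mass is radiated.

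For fixed large $m$ and fixed $E\le(2d-1)m$, both constraints are nearly saturated (see \eqref{shell}). The conclusion therefore also holds, with probability tending to one, on the thin shells of \cite{Ch}, where $M$ and $H$ are confined to short intervals.

Our second ensemble is the Gibbs measure
\begin{equation}\label{gibbs}
d\mu_{\beta,m}\propto e^{-\beta H(f)}1_{\{M(f)\le m\}}\,df .
\end{equation}
The measure of \cite{CK} on the torus of mesh $1/L$, with inverse temperature $\beta_0$ and cutoff $B$, is of this form. Indeed, dividing the field by $L$ and rescaling time turns their equation into \eqref{dnls}, and their measure into $\mu_{\beta,m}$ with
\[
m=BL^{d-2},\qquad \beta=2\theta n/m^2,\qquad \theta=\beta_0B^2 .
\]
We will use the following calculus fact from \cite{CK}. There is a number $\theta_c\approx2.4554$ such that $\theta x^2+\log(1-x)$ is maximized on $[0,1)$ only at $0$ if $\theta<\theta_c$, only at
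\[
x^*(\theta):=\frac12+\frac12\sqrt{1-\frac2\theta}
\]
if $\theta>\theta_c$, and at exactly these two points if $\theta=\theta_c$.

\begin{thm}\label{transition}
Take any $\alpha\in(0,1)$. There is a constant $C$ depending only on $d$ and $\alpha$ such that if $L\ge C$ and $C\le m\le L^{d-1-\alpha}$, then for every $\beta\ge0$ a sample $\psi$ from $\mu_{\beta,m}$ resolves with probability $\ge1-\exp(-L^{\alpha/4})$.

Next, let $L$ and $m$ tend to infinity in this range, with $\beta=2\theta n/m^2$ for a fixed $\theta\ge0$. If $\theta<\theta_c$, then $\psi$ scatters with probability tending to one. If $\theta>\theta_c$, then $\ms(\psi)/m\ra x^*(\theta)$ in probability. If $\theta=\theta_c$, then with probability tending to one, either $\psi$ scatters or $\ms(\psi)/m=x^*(\theta_c)+o(1)$.
\end{thm}

Our last theorem shows that the exceptional sets above are really present. Two tall neighboring sites can keep different frequencies forever, and this behavior is stable. Let $\mathbf 1_x$ be the indicator function of the site $x$, and let $e_1=(1,0,\dots,0)$.

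\begin{thm}\label{counter}
There is $\delta>0$ depending only on $d$ such that the following holds. If $\lambda\ge\delta^{-2}$ and $\|f-\sqrt\lambda\,(\mathbf 1_0+\sqrt3\,\mathbf 1_{e_1})\|<\delta$, then there is $u_+\in\ell^2$ such that $u(t)-e^{it\Delta}u_+$ approaches in $\ell^2$ an invariant two-torus of exponentially localized functions. Moreover, $|u(t,0)|$ and $|u(t,e_1)|$ eventually exceed $\sqrt\lambda/2$, and
\[
\lim_{t\ra\infty}\frac1t\arg\frac{u(t,e_1)}{u(t,0)}\in[\lambda,3\lambda].
\]
In particular, $f$ does not resolve, even if \eqref{resolve} is relaxed to allow finitely many solitons receding from one another.
\end{thm}

These results have limitations. The proof of Theorem \ref{main} shows that the peak which becomes the soliton is already present at time zero, so we do not prove that solitons form out of radiation. Moderate masses are not covered, because our stability argument needs the soliton to be tall. At $m=L^{d-1}$ the nonlinear phase that the radiation acquires before escaping is of order one, and our method stops there. The cases $d=1,2$ and the continuum equation are not treated.

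Section \ref{prelim} contains the lemmas. Theorems \ref{main}, \ref{transition} and \ref{counter} are proved in Sections \ref{mainproof}, \ref{transproof} and \ref{counterproof}, respectively.

\section{Preliminary lemmas}\label{prelim}
The letters $C$ and $c$ denote positive constants that depend only on $d$ and $\alpha$ unless otherwise indicated, and may vary between occurrences. We always assume that $L\ge C$ and $C\le m\le L^{d-1-\alpha}$, so that $n/m\ge L^{1+\alpha}$. We write $\jb t=1+|t|$, and $|x|$ for the $\ell^1$ norm of $x\in\zz^d$. Define $\eta_0<\eta$ by
\[
\eta_0^2=L^{-1-2\alpha/3},\qquad \eta^2=L^{-1-\alpha/3}.
\]

\subsection{Volume Estimates}
In this subsection $A=A_V$, and $\psi$ is uniform on $K$. Note that $\|A\|\le2d$, $\mathrm{tr}\,A=0$ and $\mathrm{tr}\,A^2\ge3n$. Fix a constant $R\ge10^4d^2$. Its value will be chosen in Section \ref{mainproof} in terms of $d$, and constants in this subsection may depend on it. Let
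\[
I(f):=\max_x|f_x|^2,\qquad \Omega(f):=\max\{I(f),R\}.
\]
Outside a null set the maximum is attained at a single site $x$, the \emph{peak}. We will often shift $J=|f_x|^2$ by a constant while keeping $\arg f_x$ and the other coordinates fixed. This preserves volume. Since $\partial H/\partial J=2d-J-\mathrm{Re}(\bar f_x(Af)_x)/J$, we have
\begin{equation}\label{peak}
-J\le\frac{\partial H}{\partial J}\le4d-J
\end{equation}
as long as $x$ is the peak.

Let $\bb=\{f\in\cc^V:M(f)\le m\}$. Call $f\in\bb$ \emph{$\ep$-white} if
\[
M(f)\ge(1-\ep)m,\quad |\jb{f,Af}|\le\ep m,\quad \|Af\|^2\ge m,\quad \sum_{x:|f_x|^2>\ep}|f_x|^2\le\ep m .
\]

\begin{lmm}\label{white}
For $\ep\in(0,1/2)$ and $\Gamma>0$ there is $C_1=C_1(d,\ep,\Gamma)$ such that if $m,L\ge C_1$ and $E\ge-\Gamma m$, then the points of $\bb$ that are not $\ep$-white have total volume at most $e^{-n/C_1}\vol(K)$.
\end{lmm}
\begin{proof}
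A uniform point of $\bb$ can be written as $f=\sqrt M\,g/\|g\|$, where $g$ is a standard complex Gaussian vector and $\pp(M<(1-\ep)m)=(1-\ep)^n$. The quantities $\|g\|^2$, $\jb{g,Ag}$ and $\|Ag\|^2$ are sums of $n$ independent exponential variables with bounded weights. Their means are $n$, $0$ and at least $3n$. By Chernoff's bound, the first three conditions and the inequality $\|g\|^2\ge n/2$ hold outside an event of probability exponentially small in $n$.

If $\|g\|^2\ge n/2$ and the fourth condition fails, then $\sum Y_x\ge\ep n/2$, where $Y_x=|g_x|^21_{\{|g_x|^2>\ep n/2m\}}$. For large $L$ we have $\mathbb E e^{Y_x/2}\le e^{\ep/8}$, so this has probability at most $e^{-\ep n/8}$. Thus the non-white points have volume at most $e^{-c_1n}\vol(\bb)$, where $c_1=c_1(d,\ep)>0$.

Now fix a site $o$ and let $J=\sqrt{2(4d+\Gamma)m}$. If $J\le|f_o|^2\le J+1$ and the other sites have total mass at most $m-J-1$, then $f\in K$. Since $\vol(\bb)=(\pi m)^n/n!$ and $n\ge m$, this gives
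\[
\vol(K)\ge\Bigl(1-\frac{J+1}m\Bigr)^n\vol(\bb)\ge e^{-c_1n/2}\vol(\bb)
\]
when $m$ is large enough.
\end{proof}

The next lemma says that unused mass is unlikely, even if we allow a proportional excess of energy in exchange. For $s>0$ let
\[
K_s:=\bigl\{f: M(f)\le m-\sigma\text{ and }H(f)\le E+\tfrac45\sigma\Omega(f)\text{ for some }\sigma\ge s\bigr\}.
\]

\begin{lmm}\label{slack}
For $L^{-2}\le s\le1$, $\vol(K_s)\le C(\log L)e^{-csn/m}\vol(K)$.
\end{lmm}
\begin{proof}
Round $\sigma$ down to a number of the form $(1.01)^js$. This shows that $K_s$ is covered by at most $C\log L$ sets of the form
\[
W=\{f: M(f)\le m-\sigma,\ H(f)\le E+0.81\,\sigma\Omega(f)\},\qquad s\le\sigma\le m .
\]
Fix one of them.

First suppose that $f\in W$ and $I(f)\ge R$. Multiply $f$ by $(1+\sigma/10m)^{1/2}$. This increases $M$ by at most $0.1\sigma$ and $H$ by at most $0.4d\sigma$. Then add $0.9\sigma$ to the mass of the peak. By \eqref{peak}, this decreases $H$ by at least
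\[
0.9\sigma(I(f)-4d)\ge0.81\sigma I(f)+0.4d\sigma .
\]
The resulting point lies in $K$. The map is injective outside a null set and multiplies volume by $(1+\sigma/10m)^n$. Hence this part of $W$ has volume at most $e^{-\sigma n/20m}\vol(K)$.

Next consider the part of $W$ where $I(f)<R$. If it is nonempty, then $E\ge-2Rm$. By Lemma \ref{white} it is enough to treat its $\ep$-white points, where $\ep$ will be small in terms of $d$ and $R$. If there is such a point $f$, then $\sigma\le\ep m$. Put
\[
\tau=\frac\sigma{4m}\le\ep,\qquad \Lambda=3d+2R+1,\qquad g=(1+\Lambda A)f,\qquad f'=f+\tau g .
\]
We have $\|g\|^2\le Cm$ and $\|f\|_6^6\le(\ep^2+R^2\ep)m$. For small $\ep$, whiteness and the convexity of $\|\cdot\|_4^4$ give
\begin{align*}
M(f')&\le M(f)+2\tau(1+\Lambda\ep)m+C\tau^2m\le M(f)+3\tau m,\\
\jb{f',Af'}&\ge\jb{f,Af}+2\tau(\Lambda-\ep)m-C\tau^2m\ge\jb{f,Af}+(2\Lambda-1)\tau m,\\
\|f'\|_4^4&\ge\|f\|_4^4-4\tau\|f\|_6^3\|g\|\ge\|f\|_4^4-\tau m .
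\end{align*}
Therefore $M(f')\le m$ and $H(f')\le H(f)-R\sigma\le E$. Since $\mathrm{tr}\,A=0$, the linear map $f\mapsto f'$ has real Jacobian at least $\exp(2n\tau-Cn\tau^2)\ge e^{n\tau}$. So these points have volume at most $e^{-\sigma n/4m}\vol(K)$.
\end{proof}

We can now describe the shape of $\psi$. Let $\mg_\emptyset=\{f:\|f\|_\infty\le\eta_0\}$. For $x\in V$, let $\mg_x$ be the set of $f$ such that $|f_x|^2>R$ and
\[
|f_y|\le\max\bigl\{\eta_0,\ 80dR^{-1/2}e^{2-2\dist(x,y)}\bigr\}\quad\text{for all }y\ne x,
\]
where $\dist$ is the graph distance. The right side is at most $1$, so these sets are disjoint. Let $\mg$ be the union of $\mg_\emptyset$ and all the $\mg_x$.

\begin{lmm}\label{shape}
$\pp(\psi\notin\mg)\le\exp(-cL^{\alpha/3})$.
\end{lmm}
\begin{proof}
Call a site $y$ \emph{bad} for $f$ if
\[
|f_y|>\max\Bigl\{\eta_0,\ \frac{80d}{\Omega(f)}\max_{z\sim y}|f_z|\Bigr\},
\]
except that the peak is never called bad when $I(f)>R$. Suppose that $f\in K$ and $y$ is bad. Obtain $f'$ by dividing $f_y$ by $\sqrt2$, and let $\sigma=|f_y|^2/2$. Then $\Omega(f')=\Omega(f)$, $M(f')\le m-\sigma$, and
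\[
H(f')-H(f)\le\frac38|f_y|^4+2d|f_y|\max_{z\sim y}|f_z|\le\Bigl(\frac34+\frac1{20}\Bigr)\sigma\Omega(f).
\]
Thus $f'\in K_{\eta_0^2/2}$. The map $f\mapsto f'$ halves volume. By Lemma \ref{slack} and a union bound over $y$, $\psi$ has a bad site with probability at most $\exp(-cL^{\alpha/3})$.

Suppose that $f$ has no bad site, and write $I=I(f)$. If $I\le R$, then looking at the peak shows that $f\in\mg_\emptyset$. Otherwise, let $x$ be the peak and $a_k=\max\{|f_y|:\dist(x,y)\ge k\}$. Then $a_0=\sqrt I$ and $a_{k+1}\le\max\{\eta_0,80da_k/I\}$. Since $80d/R\le e^{-2}$, it follows that $f\in\mg_x$.
\end{proof}

Let $V_x$ be the ball of radius $\ell=\lceil\log L\rceil$ around $x$ in $V$, and let $V_\emptyset=\emptyset$. For $x\in V\cup\{\emptyset\}$ and $f\in\mg_x$, define the \emph{radiation} of $f$ as
\[
r(f):=f\,1_{V\setminus V_x}.
\]
If $x\in V$ and $f\in\mg_x$, then $|f_y|\le\eta_0$ whenever $\dist(x,y)\ge\ell$, and
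\begin{equation}\label{core}
\|f-f_x\mathbf 1_x-r(f)\|\le C_d\bigl(R^{-1/2}+\ell^{d/2}\eta_0\bigr),
\end{equation}
where $C_d$ does not depend on $R$. Also, for $f\in\mg\cap\bb$,
\begin{equation}\label{quartic}
I(f)^2\le\|f\|_4^4\le I(f)^2+C+\eta_0^2m .
\end{equation}

\begin{lmm}\label{conc}
If $F:\cc^V\ra\rr$ is odd and $1$-Lipschitz, then
\[
\pp\bigl(\psi\in\mg,\ F(r(\psi))>\eta\bigr)\le\exp(-cL^{2\alpha/3}).
\]
\end{lmm}
\begin{proof}
Fix $x\in V\cup\{\emptyset\}$ and a function $g$ on $V_x$. Let $D$ be the set of functions $r$ on $V\setminus V_x$ such that $g+r\in K\cap\mg_x$ and $F(r)>\eta$. Take $r,r'\in D$ and let $\sigma=\|r+r'\|^2/4$. Since $F(r)-F(-r')>2\eta$, we have $\sigma\ge\eta^2$.

Replacing $g+r'$ by $g-r'$ leaves the mass unchanged. It changes the energy only through the edges leaving $V_x$, so
\[
H(g-r')\le E+C\ell^d\eta_0^2\le E+\eta^2 .
\]
Let $f$ be the midpoint of $g+r$ and $g-r'$. The parallelogram law gives $M(f)\le m-\sigma$. The function $H_0$ is convex, and $3|z|^2-\frac12|z|^4$ is convex on the unit disc. Therefore
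\[
H(f)\le E+\eta^2+3\sigma\le E+\tfrac45\sigma\Omega(f).
\]
This proves that $g+\frac12(D-D)\subseteq K_{\eta^2}$.

By the Brunn--Minkowski inequality, $\frac12(D-D)$ has at least the volume of $D$. Integrating over $g$, we get
\[
\vol\{f\in K\cap\mg_x:F(r(f))>\eta\}\le\vol(K_{\eta^2}).
\]
Sum over $x$ and apply Lemma \ref{slack}.
\end{proof}

\subsection{Dispersive Estimates}
From now on $A=\Delta+2d$ is the adjacency operator of $\zz^d$, and $U(t)=e^{itA}$. Multiplying $u$ by $e^{2dit}$ turns \eqref{dnls} into
\begin{equation}\label{gauge}
i\partial_tu+Au+|u|^2u=0 .
\end{equation}
The kernel of $U(t)$ is $\prod_{k=1}^d\kappa_t(x_k-y_k)$, where
\[
\kappa_t(j)=\frac1{2\pi}\int_{-\pi}^\pi e^{i(j\xi+2t\cos\xi)}d\xi,\qquad \sum_j|\kappa_t(j)|^2=1 .
\]
The following Bessel function bounds are classical.

\begin{lmm}\label{bessel}
For $t\ge0$ and $j\in\zz$,
\[
|\kappa_t(j)|\le C\jb t^{-1/3},\qquad |\kappa_t(j)|^2\le C\jb t^{-1/2}\jb{|j|-2t}^{-1/2}.
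\]
\end{lmm}
\begin{proof}
For $t\le1$, integrate by parts. Let $t\ge1$. At every point the second or third derivative of the phase has size at least $t$, so van der Corput's lemma gives the first bound. It implies the second if $q:=||j|-2t|\le t^{1/3}$. Otherwise, split the integral according to whether $\cos^2\xi\ge q/4t$. Where this holds, the second derivative has size at least $\sqrt{tq}$. Where it fails, the first derivative has size at least $q-2t\cos^2\xi\ge q/2$. Hence $|\kappa_t(j)|\le C(tq)^{-1/4}+C/q\le C(tq)^{-1/4}$.
\end{proof}

Say that $r\in\ell^2(\zz^d)$ is \emph{$\delta$-dispersive} if there is a bounded Lipschitz map $Z:[0,\infty)\ra\ell^2$ such that $Z(0)=r$ and
\begin{equation}\label{disp}
\|Z\|_{L^\infty\ell^\infty}+\|Z\|_{L^2\ell^\infty}+\bigl\|i\partial_tZ+AZ+|Z|^2Z\bigr\|_{L^1\ell^2}\le\delta .
\end{equation}
This property is invariant under translations, and it places no bound on $\|r\|$. The next lemma reduces it to conditions of the type handled by Lemma~\ref{conc}.

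\begin{lmm}\label{radiation}
Let $\delta>0$, and let $L$ be large in terms of $d$, $\alpha$ and $\delta$. There is a family $\mathcal F$ of at most $L^C$ odd $1$-Lipschitz functions $F:\cc^V\ra\rr$ with the following property. If $r\in\cc^V$, $\|r\|^2\le L^d$, and $F(r)\le\eta$ for all $F\in\mathcal F$, then $r$ is $\delta$-dispersive.
\end{lmm}
\begin{proof}
Let $T=L^{6d}$ and $\eta_1=\eta\log L$. For $t\ge0$, $j\in\zz$ and $x\in\zz^d$, put
\begin{gather*}
\varrho_t=L+t,\qquad D(t,j)=L+\bigl||j|-2t\bigr|,\\
b(t,j)=L^{1/3}\varrho_t^{-1/4}D(t,j)^{-1/12},\qquad a(t,x)=\prod_{k=1}^3b(t,x_k).
\end{gather*}
Thus $a(t,x)\le(L/\varrho_t)^{3/4}$. The weight is largest on the caustics $|x_k|=2t$, where lattice waves decay most slowly. For $r\in\cc^V$, let $Z$ solve the truncated equation
\begin{equation}\label{trunc}
i\partial_tZ+AZ+1_{\{t\le T\}}\min\{|Z|,\eta_1a\}^2Z=0,\qquad Z(0)=r .
\end{equation}
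The nonlinearity is odd, and at $(t,x)$ it has Lipschitz constant at most $3\eta_1^2a(t,x)^2$. So $Z$ is global, $\|Z(t)\|=\|r\|$, and $Z$ is an odd function of $r$.

Let $w$ be the difference of two solutions of \eqref{trunc} with data in $\cc^V$. We claim that
\begin{equation}\label{lip}
|w(t,x)|\le C_2\,a(t,x)\|w(0)\|\quad\text{for all }t\ge0,\ x\in\zz^d,
\end{equation}
with $C_2=C_2(d)$. For $\varrho\ge1$, conjugation by $e^{|x|/\varrho}$ changes $A$ by an operator of norm at most $C/\varrho$. Also, $\int_0^\infty\eta_1^2\|a(t)\|_\infty^2dt\le2\eta_1^2L\le1$. Gronwall's inequality on $[0,s]$ with $\varrho=\varrho_s$ therefore gives
\begin{equation}\label{weight}
\|e^{|x|/\varrho_s}w(s)\|\le C\|w(0)\| .
\end{equation}
This proves \eqref{lip} for $t\le L$, since then $a(t,x)\ge c(1+|x|/L)^{-1/4}$.

For $t\ge L$ we use the following bound, valid for $\varrho\ge1$, $z,z'\in\rr$ and $\nu\in\{0,1/3\}$:
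\begin{equation}\label{sum}
\sum_{j\in\zz}\jb{j-z}^{-1/2}\jb{j-z'}^{-\nu}e^{-|j|/\varrho}\le C\varrho^{1-\nu}(\varrho+|z|)^{-1/2}.
\end{equation}
To see this, note that because $\frac12+\nu<1$, the block $k\varrho\le j<(k+1)\varrho$ contributes at most $Ce^{-|k|}\varrho^{1-\nu}(\varrho+|z-k\varrho|)^{-1/2}$. Then use $\varrho+|z|\le\jb k(\varrho+|z-k\varrho|)$ and sum over $k$.

Let $0\le s<t$ and $l\in\zz$. If $z=l\pm2(t-s)$, then $\varrho_s+|z|\ge c\max\{\varrho_s,D(t,l)\}$. So Lemma \ref{bessel} and \eqref{sum}, with $z'=\pm2s$, yield
\begin{align*}
\sum_j|\kappa_{t-s}(l-j)|^2b(s,j)^4e^{-2|j|/\varrho_s}
&\le\frac{CL^{4/3}}{(t-s)^{1/2}\varrho_s}\cdot\frac{\varrho_s^{2/3}}{\varrho_s^{1/3}D(t,l)^{1/6}}\\
&=C\,b(t,l)^2\Bigl(\frac L{\varrho_s}\Bigr)^{2/3}\Bigl(\frac{\varrho_t}{t-s}\Bigr)^{1/2}.
\end{align*}
In the same way,
\[
\sum_j|\kappa_t(l-j)|^2e^{-2|j|/L}\le Ct^{-1/2}L\,D(t,l)^{-1/2}\le C\,b(t,l)^2 .
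\]
Now write Duhamel's formula for $w(t,x)$, and apply the Cauchy--Schwarz inequality and \eqref{weight}. The resulting sums factor over the coordinates. We use the last two displays for the first three coordinates, and bound the other factors by $1$. This gives
\[
|w(t,x)|\le Ca(t,x)\|w(0)\|\Bigl(1+\eta_1^2\int_0^{\min\{t,T\}}\frac L{\varrho_s}\Bigl(\frac{\varrho_t}{t-s}\Bigr)^{3/4}ds\Bigr).
\]
The range $s\le t/2$ contributes at most $CL\log L$ to the integral, and the range $s\ge t/2$ at most $CL$. Since $\eta_1^2L\log L\ra0$, the claim \eqref{lip} follows.

Let $\mathcal F$ consist of the real and imaginary parts of the maps
\[
r\mapsto\pm\frac{Z(t,x)}{C_2a(t,x)},\qquad |x|\le L^{7d},\quad t\in[0,T]\cap L^{-C_3}\zz,
\]
where $C_3$ is a large constant. These functions are odd, and $1$-Lipschitz by \eqref{lip}. Suppose that $r$ satisfies the hypotheses of the lemma. Then $|Z|\le2C_2\eta a$ at the listed points. For $t\le T$ and $|x|\le L^{7d}$ we have $a\ge L^{-C}$, $|\partial_t\log a|\le C$ and $|\partial_tZ|\le CL^{d/2}$. So if $C_3$ is large, then $|Z|\le\eta_1a$ throughout this region. For $t\le T$ and $|x|>L^{7d}$, the same bound follows from \eqref{weight}, applied to the pair $Z$ and $0$.

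Consequently $Z$ solves \eqref{gauge} exactly on $[0,T]$, and there the first two norms in \eqref{disp} are at most $C\eta_1\sqrt L\ra0$. For $t>T$, \eqref{lip} gives $\|Z(t)\|_\infty\le CL^{d/2}(L/t)^{3/4}$. Hence
\[
\int_T^\infty\|Z\|_\infty^2dt\le CL^{3/2-2d},\qquad \int_T^\infty\bigl\||Z|^2Z\bigr\|\,dt\le CL^{3/2-3d/2},
\]
and \eqref{disp} holds for large $L$.
\end{proof}

Let $\ell^2_\pm$ be the spaces with norms $\|g\|_\pm=\|e^{\pm|x|}g\|$. On a time interval $[0,T)$ with $T\le\infty$, put
\[
X=L^\infty\ell^2\cap L^3\ell^6\cap L^2\ell^2_-,\qquad Y=L^1\ell^2+L^2\ell^2_+ .
\]

\begin{lmm}\label{dirichlet}
Let $S$ be $\emptyset$, $\{0\}$ or $\{0,e_1\}$. Suppose that $w\in C([0,T);\ell^2)$ vanishes on $S$ and satisfies $i\partial_tw+Aw=F$ outside $S$, with $F\in Y$. Then
\[
\|w\|_X\le C(\|w(0)\|+\|F\|_Y),
\]
with $C$ independent of $T$. If $T=\infty$, then $U(-t)w(t)$ converges in $\ell^2$.
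\end{lmm}
\begin{proof}
The case $S=\emptyset$ is standard (cf.\ \cite{SK}). By Lemma \ref{bessel},
\[
\|U(t)\|_{\ell^1\ra\ell^\infty}\le C\jb t^{-1},\qquad \|U(t)\|_{\ell^2_+\ra\ell^2_-}\le C\jb t^{-3/2}.
\]
A unitary group satisfying the first bound maps $\ell^2$ into $L^3\ell^6$ \cite{KT}. The second bound is integrable in $t$. So $U$ maps $\ell^2$ into $L^2\ell^2_-$ by the $TT^*$ argument, and the Duhamel operator maps $L^2\ell^2_+$ into $L^2\ell^2_-$. By duality, $F\mapsto\int U(-s)F(s)ds$ is bounded from $Y$ to $\ell^2$. This gives the $L^\infty\ell^2$ bound and the convergence. The bound from $L^2\ell^2_+$ to $L^3\ell^6$ follows from the Christ--Kiselev lemma \cite{ChKi}, which says that an integral operator bounded from $L^p$ to $L^q$, $p<q$, remains bounded when restricted to $s<t$. Sources in $L^1\ell^2$ are handled by Minkowski's inequality.

Now let $S\ne\emptyset$. For $\mathrm{Im}\,z<0$, let $G(z)$ be the $S\times S$ block of $(A-z)^{-1}$. We claim that
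\begin{equation}\label{green}
\|G(z)^{-1}\|\le C(1+|z|).
\end{equation}
By the integrable decay of $U(t)$, $G$ extends continuously to the real axis. Also $zG(z)\ra-1$ as $z\ra\infty$. So it suffices to show that $\jb{c,G(z)c}\ne0$ for $0\ne c\in\cc^S$ and $\mathrm{Im}\,z\le0$. With $\hat A(\xi)=2\sum_k\cos\xi_k$,
\[
\jb{c,G(z)c}=\int_{[-\pi,\pi]^d}\frac{|\hat c(\xi)|^2}{\hat A(\xi)-z}\frac{d\xi}{(2\pi)^d}.
\]
If $\mathrm{Im}\,z<0$, the imaginary part is nonzero. If $z$ is real and $|z|\ge2d$, the integrand has constant sign. Suppose that $-2d<z<2d$. The function $\hat c$ depends only on $\xi_1$ and has at most one zero modulo $2\pi$. We may thus choose $\xi_1$ with $\hat c\ne0$, $\sin\xi_1\ne0$ and $|z-2\cos\xi_1|<2d-2$, and complete it to a regular point of the level set $\{\hat A=z\}$. A neighborhood of this point keeps the imaginary part away from zero as $z$ is approached from below. This proves \eqref{green}.

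We may assume that $F=0$ on $S$. Take $T<\infty$, extend $F$ by zero after time $T$, and extend $w$ by solving its equation. On all of $\zz^d$ we have $i\partial_tw+Aw=F+g$, where $g=1_SAw$ is bounded. Let $w^0$ solve the same equation without $g$, with $w^0(0)=w(0)$. Take the transform $\int_0^\infty e^{-izt}(\cdot)\,dt$ of the equation for $w-w^0$ and restrict it to $S$. This gives $G(z)\hat g(z)=-\widehat{w^0}(z)|_S$. On $S$ we have $w^0(0)=0$ and $\partial_tw^0=iAw^0$. So \eqref{green} and Plancherel's theorem, on lines $\mathrm{Im}\,z\uparrow0$, show that
\[
\|g\|_{L^2\ell^2}\le C\bigl(\|1_Sw^0\|_{L^2\ell^2}+\|1_S\partial_tw^0\|_{L^2\ell^2}\bigr)\le C\|w^0\|_{L^2\ell^2_-}.
\]
The right side is at most $C(\|w(0)\|+\|F\|_Y)$, uniformly in $T$. Now apply the case $S=\emptyset$ with source $F+g$.
\end{proof}

\subsection{Breathers and Their Stability}
We treat two cases together:
\[
N=1,\ S=\{0\},\ \nu^*=1;\qquad\quad N=2,\ S=\{0,e_1\},\ \nu^*=(1,3).
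\]
Write $S=\{x^1,\dots,x^N\}$. For $p=(\nu,\gamma)\in(0,\infty)^N\times(\rr/2\pi\zz)^N$, let
\[
\phi^0(p)=\sum_{j=1}^N\sqrt{\nu_j}\,e^{i\gamma_j}\mathbf 1_{x^j}.
\]
The following construction is that of \cite{MA,JA}. We include it because we need the estimate \eqref{phibound}.

\begin{lmm}\label{breather}
There is a ball $O$ around $\nu^*$ such that for all small $\zeta>0$ there is a $C^2$ family $\phi(p)$, $\nu\in O$, satisfying
\begin{equation}\label{profile}
i\nu\cdot\partial_\gamma\phi+\zeta A\phi+|\phi|^2\phi=0
\end{equation}
and, for all derivatives $\partial$ in $p$ of order at most two,
\begin{equation}\label{phibound}
|\partial(\phi-\phi^0)_x|\le C\zeta e^{-3|x|}.
\end{equation}
If $N=1$, then $e^{-i\gamma}\phi$ is real and independent of $\gamma$.
\end{lmm}
\begin{proof}
Let $\mathcal X_s$ be the Banach space of series $\sum_kc_k(x)e^{ik\cdot\gamma}$, where $k$ runs over the vectors in $\zz^N$ whose entries sum to $1$, the $c_k(x)$ are real, and $\sum_{k,x}\jb k^se^{3|x|}|c_k(x)|<\infty$. The left side of \eqref{profile} is a continuous polynomial map from $\rr\times\rr^N\times\mathcal X_2$ to $\mathcal X_1$. It vanishes at $(0,\nu,\phi^0(\nu,\cdot))$.

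At $\zeta=0$ and $\nu=\nu^*$, its derivative in $\phi$ acts on each site separately. Outside $S$ it multiplies $c_k$ by the odd integer $-\nu^*\cdot k$, whose size is at least $c\jb k$. If $N=1$, it is multiplication by $2$ at the origin. If $N=2$, write the value at $x^j$ as $e^{i\gamma_j}\sum_lq_le^{il(\gamma_2-\gamma_1)}$. The derivative sends $q_l$ to
\[
(\nu_j^*-2l)q_l+\nu_j^*q_{-l}.
\]
For $l=0$ this is multiplication by $2\nu_j^*$. For $l\ne0$, the block acting on $(q_l,q_{-l})$ has determinant $-4l^2$ and an inverse of norm $O(1/|l|)$. The derivative is therefore an isomorphism from $\mathcal X_2$ to $\mathcal X_1$. The implicit function theorem gives a solution in $\mathcal X_2$ that is smooth in $(\zeta,\nu)$ and equals $\phi^0$ at $\zeta=0$. This implies \eqref{phibound}.
\end{proof}

For large $\lambda$, take $\zeta=1/\lambda$ and put $\Phi(p)=\sqrt\lambda\,\phi(p)$. Then $\Phi(\nu,\gamma+\lambda\nu t)$ solves \eqref{gauge}. The next lemma says that these solutions withstand dispersive radiation of any mass.

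\begin{lmm}\label{stable}
For all sufficiently small $\delta>0$ the following holds. Let $r$ be $\delta$-dispersive and let $u$ solve \eqref{gauge}.

\textup{(a)} If $\|u(0)-r\|\le\delta$, then $U(-t)u(t)$ converges in $\ell^2$.

\textup{(b)} Let $\lambda\ge\delta^{-2}$, $p^0=(\nu^*,\gamma^0)$ and $f^0=\sqrt\lambda\,\phi^0(p^0)$. If $\|u(0)-f^0-r\|\le\delta$, then there are $\nu^\infty\in O$, $u_+\in\ell^2$ and a $C^1$ function $\gamma(t)$ such that
\[
\|u(t)-\Phi(\nu^\infty,\gamma(t))-U(t)u_+\|\ra0,\qquad \gamma'(t)\ra\lambda\nu^\infty,
\]
and
\begin{equation}\label{drift}
|\nu^\infty-\nu^*|\le C\bigl(\lambda^{-1}+\lambda^{-1/2}\max_S|u(0)-f^0|\bigr).
\end{equation}
\end{lmm}
\begin{proof}
We prove (b). All constants are independent of $\lambda$, $\delta$ and $\|r\|$. Let $[f,g]=\mathrm{Im}\sum_x\bar f_xg_x$, and let $\partial_1,\dots,\partial_{2N}$ be the derivatives in $p$. We seek a decomposition
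\begin{equation}\label{orth}
u=\Phi(p)+v,\qquad [\partial_k\phi(p),v]=0\quad(1\le k\le2N).
\end{equation}
The Jacobian in $p$ of the functions $[\partial_k\phi(p),\lambda^{-1/2}u-\phi(p)]$ is $-\mathcal J$, where
\[
\mathcal J_{kj}=[\partial_k\phi,\partial_j\phi]-\lambda^{-1/2}[\partial_j\partial_k\phi,v].
\]
The matrix $[\partial_k\phi^0,\partial_j\phi^0]$ is constant and invertible, since $[\partial_{\nu_j}\phi^0,\partial_{\gamma_j}\phi^0]=\frac12$ and different sites do not interact. By \eqref{phibound}, $\mathcal J$ is within $C\delta$ of this matrix as long as $\nu\in O$ and $\|v\|_\infty\le1$.

At $t=0$ and $p=p^0$, the functions above are bounded by the right side of \eqref{drift}, which is at most $C\delta\lambda^{-1/2}$. The contraction principle gives a solution $p(0)$ of \eqref{orth} with $|p(0)-p^0|$ bounded in the same way. Hence $\|v(0)\|_\infty\le C\delta$. The solution $p(t)$ continues in a $C^1$ manner while $\nu(t)$ stays in the concentric half of $O$ and $\|v(t)\|_\infty<1$. We work on such an interval $[0,T)$.

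The vectors $\partial_k\phi^0$ form a real basis of $\cc^S$, uniformly in $p$. So \eqref{orth} and \eqref{phibound} imply
\begin{equation}\label{slave}
\max_S|v|\le C\zeta\|v\|_- .
\end{equation}

Let $P=(0,\lambda\nu)$ and $q=\dot p-P$. The equation for $v$ is
\begin{equation}\label{veq}
\partial_tv=\mathcal Lv+\mathcal N-\sqrt\lambda\sum_jq_j\partial_j\phi,
\end{equation}
where
\[
\mathcal Lv=i(Av+2|\Phi|^2v+\Phi^2\bar v),\qquad \mathcal N=i(2\Phi|v|^2+\bar\Phi v^2+|v|^2v).
\]
We have $[f,\mathcal Lg]=-[\mathcal Lf,g]$. Differentiating \eqref{profile} gives
\[
\mathcal L\partial_k\phi=\sum_j\bigl(P_j\partial_j\partial_k\phi+(\partial_kP_j)\partial_j\phi\bigr).
\]
By \eqref{orth}, it follows that $[\partial_k\phi,\mathcal Lv]+\sum_jP_j[\partial_j\partial_k\phi,v]=0$. The time derivative of \eqref{orth} therefore reads $\sqrt\lambda\,(\mathcal Jq)_k=[\partial_k\phi,\mathcal N]$. On $S$, \eqref{slave} gives $|\mathcal N|\le C\sqrt\lambda\,\zeta^2\|v\|_-^2$. Outside $S$ we have $|\mathcal N|\le C|v|^2$ and $|\partial_k\phi|\le C\zeta e^{-3|x|}$. Hence
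\begin{equation}\label{mod}
\sqrt\lambda\,|q|\le C\zeta\|v\|_-^2 .
\end{equation}

Let $Z$ be as in \eqref{disp}, let $\mathcal E=i\partial_tZ+AZ+|Z|^2Z$, and put $w=1_{S^c}(v-Z)$. Outside $S$ we have $|\Phi|\le C\sqrt\zeta\,e^{-3|x|}\le C\delta e^{-3|x|}$. In particular $\|w(0)\|\le C\delta$. By \eqref{slave},
\begin{equation}\label{vloc}
\|v\|_-\le C\|w+Z\|_-\le C(\|w\|_-+\|Z\|_\infty).
\end{equation}
Outside $S$, $w$ satisfies $i\partial_tw+Aw=F_1+F_2$, where
\[
F_1=-\mathcal E-|Z+w|^2(Z+w)+|Z|^2Z,
\]
and $F_2$ consists of $-A(1_S(v-Z))$ and the terms from \eqref{veq} that contain $\Phi$ or $q$. Thus $|F_1|\le|\mathcal E|+C|Z|^2|w|+C|w|^3$. By \eqref{slave}, \eqref{mod} and \eqref{vloc},
\[
\|1_{S^c}F_2\|_+\le C\delta\|w\|_-+C\|Z\|_\infty .
\]
Lemma \ref{dirichlet} and \eqref{disp} now give
\[
\|w\|_X\le C\bigl(\delta+\delta\|w\|_X+\|w\|_X^3\bigr).
\]
For small $\delta$, continuity in $T$ implies $\|w\|_X\le C\delta$. It follows that
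\[
\|v\|_{L^\infty\ell^\infty}+\|v\|_{L^2\ell^2_-}\le C\delta,\qquad \int_0^T|\dot\nu|\,dt\le C\lambda^{-3/2}.
\]
So we may take $T=\infty$, and $\nu(t)$ has a limit $\nu^\infty$ satisfying \eqref{drift}.

By Lemma \ref{dirichlet}, $U(-t)w(t)$ converges. So does $U(-t)Z(t)$, because $\mathcal E$ and $|Z|^2Z$ belong to $L^1\ell^2$. Let $u_+$ be the sum of the two limits. Free waves tend to zero in $\ell^2_-$, so $\|v\|_-\ra0$ by \eqref{vloc}, and $q\ra0$ by \eqref{mod}. Finally,
\[
v=w+Z+1_S(v-Z)=U(t)u_++o(1)
\]
in $\ell^2$. This proves (b). Part (a) is the same argument with $S=\emptyset$, $\Phi=0$ and $F_2=0$.
\end{proof}

\section{Proof of Theorem \ref{main} (Soliton Resolution)}\label{mainproof}
Fix $\delta$ as in Lemma \ref{stable}. Choose $R\ge\max\{10^4d^2,\delta^{-2}\}$ so that $C_dR^{-1/2}\le\delta/2$ in \eqref{core}. Let $\mathcal F$ be the family from Lemma \ref{radiation}, and define
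\[
\mathcal A:=\{f\in\mg\cap\bb: F(r(f))\le\eta\text{ for all }F\in\mathcal F\}.
\]
This set does not depend on $E$. By Lemmas \ref{shape} and \ref{conc},
\begin{equation}\label{good}
\pp(\psi\notin\mathcal A)\le e^{-cL^{\alpha/3}}+L^Ce^{-cL^{2\alpha/3}}\le\tfrac12\exp(-L^{\alpha/4}).
\end{equation}

\subsection{Resolution}
Take any $f\in\mathcal A$. By Lemma \ref{radiation}, $r(f)$ is $\delta$-dispersive. If $f\in\mg_\emptyset$, then $f=r(f)$, and $f$ scatters by Lemma \ref{stable}(a).

Suppose that $f\in\mg_x$ for some $x\in V$, and translate $x$ to the origin. By \eqref{core}, Lemma \ref{stable}(b) applies with $N=1$, $\lambda=I(f)$ and $f^0=f_x\mathbf 1_x$. Here $\Phi(\nu^\infty,\gamma)=e^{i\gamma}Q$, and \eqref{profile} says that
\[
\Delta Q+Q^3=(\lambda\nu^\infty-2d)Q .
\]
Multiplying by $e^{-2dit}$ to return to \eqref{dnls}, we obtain \eqref{resolve}. Since $f=f^0$ on $S$, \eqref{drift} and \eqref{phibound} give $\|Q\|^2=\lambda+O(1)$. Thus every $f\in\mathcal A$ resolves, and
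\begin{equation}\label{masspeak}
|\ms(f)-I(f)|\le C .
\end{equation}

\subsection{Mass of the Soliton}
Suppose that $f\in K\cap\mg\setminus\mg_\emptyset$ and $H(f)\le E-I(f)/L$. By \eqref{peak}, removing mass $1/L$ from the peak sends $f$ into $K_{1/L}$. This map is injective and preserves volume. The points of $K$ with $M\le m-1/L$ already lie in $K_{1/L}$. By Lemma \ref{slack}, outside an event of probability $\exp(-cL^\alpha)$,
\begin{equation}\label{shell}
M(\psi)>m-\frac1L,\qquad\text{and}\qquad H(\psi)>E-\frac{I(\psi)}L\ \text{ if }\psi\in\mg\setminus\mg_\emptyset .
\end{equation}

Assume \eqref{shell} and $\psi\in\mathcal A$. Write $I=I(\psi)$ and $H_0=H_0(\psi)$. By \eqref{quartic} and $H(\psi)\le E$,
\[
2(H_0-E)\le I^2+C+\eta_0^2m .
\]
In the other direction, either $\psi\in\mg_\emptyset$ and $I\le1$, or \eqref{shell} gives $I^2\le2(H_0-E)+2I$. Together with \eqref{masspeak}, this shows that
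\[
\Bigl|\ms(\psi)-\sqrt{2(H_0-E)_+}\Bigr|\le C+\eta_0\sqrt m\le\frac\ep2\sqrt m
\]
for large $m$ and $L$.

It remains to replace $H_0$ by $2dm$. Let $\Gamma=32d^2/\ep^2$. If $E<-\Gamma m$, the replacement changes the square root by at most $4dm/\sqrt{2\Gamma m}=\ep\sqrt m/2$. If $E\ge-\Gamma m$, apply Lemma \ref{white} with $\ep'=\ep^2/(16d+8)$. Outside an event of probability exponentially small in $n$, it gives $|H_0-2dm|\le(2d+1)\ep'm$, and the change is again at most $\ep\sqrt m/2$. This proves \eqref{formula}, and adding the error probabilities completes the proof.

\section{Proof of Theorem \ref{transition} (Dynamical Phase Transition)}\label{transproof}
For $\beta>0$,
\[
e^{-\beta H(f)}1_{\{M(f)\le m\}}=\int_\rr\beta e^{-\beta E}1_{K(m,E)}(f)\,dE .
\]
So $\mu_{\beta,m}$ is a mixture of the uniform distributions on the sets $K(m,E)$. For $\beta=0$ it is the uniform distribution on $K(m,4dm)$. Since \eqref{good} is uniform in $E$, it holds under $\mu_{\beta,m}$ as well. This proves the first assertion.

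Now let $\beta=2\theta n/m^2$ and $m\ra\infty$. Then $\beta m=o(n)$.

\subsection{Supercritical Dynamics}
For a fixed site $o$ and $0\le x<1$, the set $\{f\in\bb:|f_o|^2\ge xm\}$ has volume $(1-x)^n\vol(\bb)$. On this set, $-\beta H\ge\theta x^2n-o(n)$. So the normalizing constant in \eqref{gibbs} is at least
\[
\vol(\bb)\exp\Bigl(n\max_x\bigl(\theta x^2+\log(1-x)\bigr)-o(n)\Bigr).
\]
On the other hand, by \eqref{quartic}, the integral of $e^{-\beta H}$ over the set of $f\in\mathcal A$ with $x\le I(f)/m\le x+1/n$ is at most
\[
n\,\vol(\bb)\exp\bigl(n(\theta x^2+\log(1-x))+o(n)\bigr),
\]
uniformly in $x$. Summing over $x\in n^{-1}\zz\cap[0,1)$, we recover the conclusion of \cite{CK} in the present range: the distance from $I(\psi)/m$ to the set of maximizers of $\theta x^2+\log(1-x)$ tends to zero in probability. This holds for every $\theta\ge0$. In view of \eqref{masspeak}, it settles the case $\theta>\theta_c$.

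\subsection{Subcritical and Critical Dynamics}
Let $\theta\le\theta_c$. We have to rule out a soliton of mass $o(m)$. Let
\[
W=\{f\in\mathcal A\setminus\mg_\emptyset: I(f)\le m/30\}.
\]
Given $f\in W$, remove unit mass from the peak and multiply the result by $(1+1/m)^{1/2}$. This maps $W$ injectively into $\bb$ and multiplies volume by at least $e^{n/2m}$. By \eqref{peak}, it increases $H$ by at most $m/30+4d$. For large $m$, it therefore increases $\beta H$ by at most $n/4m$. Hence $\mu_{\beta,m}(W)\le e^{-n/4m}\ra0$.

Thus, with probability tending to one, $I(\psi)\le m/30$ implies that $\psi\in\mathcal A\cap\mg_\emptyset$, and so that $\psi$ scatters. Combined with the previous subsection, this proves the assertions for $\theta<\theta_c$ and $\theta=\theta_c$.

\section{Proof of Theorem \ref{counter} (Exceptional Data)}\label{counterproof}
Apply Lemma \ref{stable}(b) with $N=2$, $r=0$ and $\gamma^0=0$. Returning to \eqref{dnls},
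\[
u(t)=e^{-2dit}\Phi(\nu^\infty,\gamma(t))+e^{it\Delta}u_++o(1)\quad\text{in }\ell^2 .
\]
The torus $\{\Phi(\nu^\infty,\gamma)\}_\gamma$ is invariant under the flow and under constant phase rotations. It is exponentially localized by \eqref{phibound}. Since free waves tend to zero at each site,
\[
u(t,x^j)=e^{-2dit}\sqrt\lambda\,\Bigl(\sqrt{\nu_j^\infty}\,e^{i\gamma_j(t)}+O(1/\lambda)\Bigr)+o(1),\qquad j=1,2 .
\]
By \eqref{drift}, $\nu^\infty=(1,3)+O(\delta^2)$. For small $\delta$ this gives the lower bounds on the moduli. It also shows that a continuous argument of $u(t,e_1)/u(t,0)$ equals $\gamma_2(t)-\gamma_1(t)+O(1)$ for large $t$. The limit in the theorem is therefore $\lambda(\nu_2^\infty-\nu_1^\infty)\in[\lambda,3\lambda]$.

Finally, suppose that $u$ were asymptotic to a free wave plus finitely many rotated and translated solitons whose mutual distances tend to infinity. At each late time exactly one of them would be within a bounded distance of the origin. The ratio $u(t,e_1)/u(t,0)$ would then approach a finite set of nonzero numbers. Being continuous, it would converge, which contradicts the linear growth of its argument.

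\end{document}
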